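# Counting subgroups and curves of every type with a power saving error term

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sasaki proved that a mapping class group orbit of conjugacy classes of finitely generated subgroups of a surface group grows asymptotically like $cL^{6g-6+2r}$. We prove this with a power saving error term, with an exponent independent of the subgroup. The result holds on closed and cusped surfaces, and for every finite-index subgroup of the mapping class group. For cyclic subgroups it makes Mirzakhani's curve counting theorem effective for all topological types.

## 1. Introduction

Let $\Sigma=\mathbb H/\pi$ be an orientable finite-area hyperbolic surface of genus $g$ with $r$ cusps, and assume $h=6g-6+2r>0$. Let $\Gamma$ have finite index in the mapping class group $\mathrm{Mod}$. We write $\mathrm{ML}$ for the space of compactly supported measured laminations, $m$ for Thurston measure, $\ell$ for hyperbolic length and $i$ for intersection number.

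Let $H<\pi$ be finitely generated, with at least two limit points. Following Sasaki [S1], let $\mathcal B[H]$ be half the sum of the boundary geodesics of its convex core. If $H$ is cyclic, $\mathcal B[H]$ is the core geodesic. Extend $\mathcal B$ linearly to finite formal sums $J=\sum a_j[H_j]$ with real $a_j>0$.

### Previous results

Mirzakhani [M1, M2] and Erlandsson–Souto [ES] found the asymptotic growth of the orbit of any weighted multicurve. Sasaki [S1, Theorem 1] deduced that, when $\mathcal BJ\ne0$,
$$\#\{J'\in\Gamma J:\ \ell(\mathcal BJ')\le L\}\sim cL^h .$$
These results have no error term. A power saving error term was known for:

- simple geodesics on a once-punctured torus (McShane–Rivin [MR]);
- rational **simple** multicurves on **closed** surfaces (Eskin–Mirzakhani–Mohammadi [EMM]);
- **filling** curves and multicurves on **closed** surfaces (Arana-Herrera [AH, III]).

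Wright [W, Problem 18.2] asked for an effective count of non-simple multicurves. The non-filling case is left open in [AH, III], and I know of no later solution.

### New results

Call a geodesic current $\beta$ *bounded* if the $\beta$-mass of the lines meeting a unit ball in $\mathbb H$ is bounded independently of the ball. This condition is $\mathrm{Mod}$-invariant, and it holds for compactly supported currents. Call $\beta$ *admissible* if it is bounded and $i(\cdot,\beta)>0$ on $\mathrm{ML}\setminus\{0\}$. The Liouville current, for which $i(\cdot,\beta)=\ell$, is admissible. So is every filling current on a closed surface. Put
$$v(\beta)=m\{\xi\in\mathrm{ML}: i(\xi,\beta)\le1\}.$$

**Theorem A.** *There is $\kappa=\kappa(g,r,\Gamma)>0$ with the following property. For every $J$ with $\mathcal BJ\neq0$ there is $c(J)>0$ such that, for every admissible $\beta$,*
$$\#\{J'\in\Gamma J:\ i(\mathcal BJ',\beta)\le L\}=c(J)\,v(\beta)\,L^h+O(L^{h-\kappa}).$$

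Taking $\beta$ to be the Liouville current gives Sasaki's Theorem 1 with a power saving. Theorem A follows from the next result.

**Theorem B.** *There is $\kappa=\kappa(g,r,\Gamma)>0$ with the following property. Let $\gamma=(\gamma_1,\dots,\gamma_p)$ be any tuple of primitive closed geodesics and let $\Phi$ be any norm on $\mathbb R^p$. There is $c(\gamma,\Phi)>0$ such that, for every admissible $\beta$,*
$$\#\{\gamma'\in\Gamma\gamma:\ \Phi\big(i(\gamma'_1,\beta),\dots,i(\gamma'_p,\beta)\big)\le L\}=c(\gamma,\Phi)\,v(\beta)\,L^h+O(L^{h-\kappa}).$$

The constant is computed in (7.3). The new cases include curves that are neither simple nor filling, such as figure eights, as well as general cusped surfaces and arbitrary real weights. The exponent $\kappa$ is not explicit. I do not claim a rate for Sasaki's weak-$*$ convergence theorem on subset currents.

### Method and credits

We study the matrix of intersection numbers $i(\phi c_k,c_l)$, where $\phi\in\Gamma$ and the $c_k$ are fixed curves. Exponential mixing gives the joint distribution of one row and one column. A second moment argument then shows that the matrix is usually close to rank one. A separate estimate controls the infinite stabilizer of a non-filling curve.

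Counting by mixing goes back to Margulis and is used in [ABEM, EMM, AH]. Theorem 6.2 is an analogue of Arana-Herrera's bisector count and tracking principle [AH, I and II], with a different proof. Passing from general curves to simple ones by resolving crossings is an idea of Erlandsson–Souto [ES].

## 2. Background

Exponents $A\ge1$ and $\kappa\in(0,1)$ depend only on $g,r,\Gamma$, and may change from line to line. Constants $C$ and implied constants may also depend on fixed data such as curves, currents and radii. They never depend on $L,\delta,\varepsilon,\phi$ or a test function. We take $L$ large. The norm $\|G\|_{\rm Lip}$ is the supremum of $|G|$ plus its Lipschitz constant. From now on a *multicurve* has positive integer weights and may have crossings.

We use the following known facts.

**(F1) Coordinates** [FLP, PH]. There are simple closed curves $c_1,\dots,c_n$ such that $I(\nu)=(i(\nu,c_k))_k$ is injective on $\mathrm{ML}$. It identifies $\mathrm{ML}$ with a finite union of $h$-dimensional polyhedral cones in $\mathbb R^n$, on each of which $m$ is a multiple of Lebesgue measure. Intersection with a simple multicurve is piecewise linear.

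Use the $\ell^1$ norm on $\mathbb R^n$ and put $\sigma=\sum c_k$. This multicurve fills. For a current $\nu$ and a mapping class $\phi$, put
$$\|\nu\|=i(\nu,\sigma),\qquad \|\phi\|=i(\phi\sigma,\sigma)=\|\phi^{-1}\|.$$
On $\mathrm{ML}$ we have $\ell\asymp\|\cdot\|$. Let $P$ be the unit sphere of $\mathrm{ML}$, and write $dm=ht^{h-1}dt\,dm_1$ in polar coordinates.

**(F2) Lipschitz estimate** (Rees [Re], Luo–Stong [LS]). For $x,y,\zeta\in\mathrm{ML}$,
$$|i(x,\zeta)-i(y,\zeta)|\ll\|x-y\|\,\|\zeta\|.$$
This is usually stated in Dehn–Thurston coordinates, which are bi-Lipschitz to ours. It implies $\|\phi x-\phi y\|\ll\|\phi\|\,\|x-y\|$.

**(F3) Growth.** We have $\#\{\phi\in\mathrm{Mod}:\|\phi\|\le R\}\ll R^h$. This follows from the count of the orbit of $\sigma$ [M2, ES], whose stabilizer is finite.

**(F4) Quadratic differentials** [GM, Ma, V, ABEM]. Nonzero marked integrable quadratic differentials correspond to pairs $(x,y)\in\mathrm{ML}^2$ with $i(x+y,\cdot)>0$ on $P$. The area is $a=i(x,y)$. Writing $(x,y)=\sqrt a\,q$ with $q$ in the unit-area locus $Q^1$, we have
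$$dm\,dm=ha^{h-1}da\,dq,$$
where $dq$ is Masur–Veech measure. The quotient $Y=Q^1/\Gamma$ has finite measure, and the $\mathrm{SL}_2(\mathbb R)$-action on it is ergodic. The diagonal subgroup acts by $g_L(x,y)=(x/L,Ly)$.

A rotation $r_\theta$ moves $(x,y)$ by $O(|\theta|(\|x\|+\|y\|))$, as one sees by measuring the flat geodesic representatives of the $c_k$. Give $Y$ its probability measure, and define $V>0$ by
$$\int_{Q^1}f\,dq=V\int_Y\sum_{\phi\in\Gamma}f\circ\phi .$$

**(F5) Spectral gap** (Avila–Resende [AR, Theorem 1.1]). For all $(g,r)$ with $h>0$, the $\mathrm{SL}_2(\mathbb R)$-representation $L^2_0(Q^1/\mathrm{Mod})$ has no almost invariant vectors. By Ratner's theorem [Ra; AGY, Appendix B], this property for $L^2_0(Y)$ implies
$$\Big|\int_Y(u\circ g_L)\,v-\int_Yu\int_Yv\Big|\ll L^{-\kappa}\mathcal S(u)\mathcal S(v),\tag{2.1}$$
where $\mathcal S(u)=\|u\|_2+\sup_{\theta\ne0}|\theta|^{-1}\|u\circ r_\theta-u\|_2$.

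**Lemma 2.1.** *Estimate (2.1) holds for every finite-index $\Gamma$.*

*Proof.* Passing to a subgroup, assume $\Gamma$ is normal, with quotient $D$. Suppose $L^2_0(Y)$ contains an almost invariant sequence of real unit vectors. By ergodicity it tends weakly to zero. We can therefore choose $|D|+1$ subsequences $(u^a_j)_j$ that are asymptotically orthonormal.

The functions $k^{ab}_j=|D|^{-1}\sum_{s\in D}(u^a_ju^b_j)\circ s$ are bounded and almost invariant in $L^1(Q^1/\mathrm{Mod})$. Their signed square roots are almost invariant in $L^2$, hence asymptotically constant by (F5). So the matrices $(k_j^{ab})$ tend to the identity in $L^1$. At every point they are Gram matrices of $|D|+1$ vectors in $\mathbb R^{|D|}$, and so are singular. This is a contradiction. ∎

**Lemma 2.2.** *If $\lambda\ne\lambda'$ are simple multicurves, possibly zero, then*
$$m_1\{\xi\in P:|i(\lambda,\xi)-i(\lambda',\xi)|\le\varepsilon\}\ll\varepsilon.$$

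*Proof.* By piecewise linearity it suffices to show that the difference does not vanish on an open cone $U$. Suppose it does, and take a pseudo-Anosov $f$ with attracting lamination in $U$. For large $j$ all the $f^jc_k$ lie in $U$. Then $I(f^{-j}\lambda)=I(f^{-j}\lambda')$, a contradiction. ∎

For a compactly supported current $\nu$, define
$$\operatorname{fill}(\nu)=\min_{\zeta\in P}i(\nu,\zeta).$$
By (F2), $\operatorname{fill}(\nu+x)$ is Lipschitz in $x\in\mathrm{ML}$, uniformly in $\nu$. Testing against the curves $\phi^{-1}c_k$ gives
$$\operatorname{fill}(\nu)\,\|\phi\|\le\|\phi\nu\|.\tag{2.2}$$

**Lemma 2.3.** *Let $\lambda,\mu\in\mathrm{ML}$ and $0<\delta\le1$. If $\operatorname{fill}(\mu+\phi\sigma/L)$ and $\operatorname{fill}(\lambda+\phi^{-1}\sigma/L)$ are at least $\delta$, then $\operatorname{fill}(\mu+\phi\lambda/L)$ and $\operatorname{fill}(\lambda+\phi^{-1}\mu/L)$ are at least $\delta^2-L^{-2}$.*

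*Proof.* Let $\zeta\in P$. Testing the first hypothesis on $\phi\zeta$ gives $i(\phi^{-1}\mu,\zeta)+1/L\ge\delta\, i(\phi^{-1}\sigma,\zeta)$. Hence
$$i(\lambda+\phi^{-1}\mu/L,\zeta)\ge\delta\, i(\lambda+\phi^{-1}\sigma/L,\zeta)-L^{-2}\ge\delta^2-L^{-2}.$$
The other bound is symmetric. ∎

## 3. Resolving crossings with bounded error

For a line $l\subset\mathbb H$, let $s_l$ equal $0$ on $l$ and $\pm\frac12$ on its two sides. For a bounded current $\beta$, put
$$d_\beta(x,y)=\int|s_l(x)-s_l(y)|\,d\beta(l).$$
This pseudometric, used in [BIPP], is $\pi$-invariant, additive along geodesics, and $O(1+d_{\mathbb H})$. Let $\tau(a)$ be the stable translation length of $a\in\pi$ for $d_\beta$. It vanishes if $a$ is trivial or parabolic. If $a$ is hyperbolic and $p$ is on its axis, then $\tau(a)=d_\beta(p,ap)=i(a,\beta)$.

Let $\Delta(\beta)$ be the supremum of $\min\{\beta(E),\beta(E')\}$ over Borel sets of lines such that every line of $E$ crosses or equals every line of $E'$. This quantity is $\mathrm{Mod}$-invariant. It vanishes for laminations without closed leaves. The next lemma is a variant of a result of De Rosa–Martínez-Granado [DM].

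**Lemma 3.1.** *If $\beta$ is bounded, then $\Delta(\beta)<\infty$. With $\delta=5\Delta(\beta)$, the Gromov products of $d_\beta$ at any base point satisfy*
$$(x|z)\ge\min\{(x|y),(y|z)\}-\delta.\tag{3.1}$$

*Proof.* Take $E,E'$ as above, with $E$ compact by inner regularity. If two lines of $E$ are at distance at least $1$, every line of $E'$ passes uniformly close to the midpoint of their common perpendicular. Otherwise, by thinness of triangles, all lines of $E$ pass uniformly close to one point: project an origin onto the line of $E$ farthest from it. In both cases $\min\{\beta(E),\beta(E')\}\ll1$.

Given four points, discard the lines through them, which have mass at most $4\Delta$. Let $w_1,w_2,w_3$ be the masses of the remaining lines that split the points into two pairs in each of the three ways. Lines of different kinds cross, so the two smallest $w_j$ are at most $\Delta$. The three sums of opposite distances have the form $T-2w_j$, so the two largest differ by at most $2\Delta$. After restoring the discarded lines they differ by at most $10\Delta$. This is equivalent to (3.1). ∎

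**Proposition 3.2.** *For each multicurve $\omega\neq0$ there is a finite set $\mathcal R(\omega)$ of nonzero simple multicurves such that, for every bounded $\beta$,*
$$0\le i(\omega,\beta)-\max_{\lambda\in\mathcal R(\omega)}i(\lambda,\beta)\le C_\omega\Delta(\beta).$$
*On $\mathrm{ML}$ we have exactly $i(\omega,\cdot)=\max_\lambda i(\lambda,\cdot)$.*

The exact formula goes back to D. Thurston [T].

*Proof.* Suppose $\omega$ has a crossing. Let $\omega_1,\omega_2$ be its two smoothings there, pulled tight, with trivial and peripheral components dropped. We show
$$0\le i(\omega,\beta)-\max_j i(\omega_j,\beta)\le30\delta.\tag{3.2}$$
Both smoothings have smaller hyperbolic length, and only finitely many multicurves have bounded length. So induction gives the inequality. The exact formula follows because laminations without closed leaves are dense. It shows that $\mathcal R(\omega)\neq\{0\}$, so $0$ can be removed from $\mathcal R(\omega)$.

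Base Gromov products at a lift $p$ of the crossing. Write $|a|=d_\beta(p,ap)$ and $(a|b)=(ap|bp)$. We use the standard bound
$$\tau(a)\ge|a^2|-|a|-2\delta=|a|-2(a|a^{-1})-2\delta.\tag{3.3}$$
To check it, call the right side $e$. The four-point condition for $p,ap,a^2p,a^jp$ gives $\max\{|a^j|,|a^{j-2}|\}\ge|a^{j-1}|+e$. If $e>0$, induction gives $|a^j|\ge|a^{j-1}|+e$.

We also use the following statement:
$$\text{if }(a^{-1}|b),(b^{-1}|a)\le\delta\text{ and }|a|,|b|>4\delta,\text{ then }\tau(ab)\ge|a|+|b|-10\delta.\tag{3.4}$$
Indeed, $|ab|\ge|a|+|b|-2\delta$, and both $(a|ab)$ and $(b^{-1}|(ab)^{-1})$ exceed $3\delta$. Two applications of (3.1) force $(ab|(ab)^{-1})\le3\delta$. Now apply (3.3).

The crossing determines four rays from $p$, and four corners between adjacent rays. Gromov products increase along rays and vanish for opposite rays. By (3.1), two adjacent corners cannot both contain products larger than $\delta$. So there are two opposite corners in which all products are at most $\delta$. Call them *good*.

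In each case below, the part of $\omega$ being smoothed has $\beta$-length $|a|+|b|$. The left inequality of (3.2) is then the triangle inequality.

*Case 1: two components $a,b$ whose axes cross at $p$.* The smoothings are $ab$ and $ab^{-1}$. After inverting $b$ if necessary, the good corners are $(a^{-1},b)$ and $(b^{-1},a)$. By (3.4) and symmetry we may assume $|b|\le4\delta$.

The points $a^{-1}p$ and $bap$ lie on opposite sides of the axis of $b$. The segment joining them meets this axis at a point $z$. If $z$ is on the forward ray from $p$, then
$$d_\beta(a^{-1}p,z)\ge|a|+d_\beta(p,z)-2\delta,\qquad d_\beta(z,bap)\ge|a|-d_\beta(p,z)-|b|.$$
Otherwise $z$ is on the backward ray from $bp$, and the other good corner gives the symmetric estimates. Either way $|aba|\ge2|a|-|b|-2\delta$. By (3.3),
$$\tau(ab)\ge|abab|-|ab|-2\delta\ge|a|-3|b|-4\delta\ge|a|+|b|-20\delta.$$

*Case 2: a self-crossing splits one component into loops $a,b$.* The rays towards $ap$ and $b^{-1}p$ are opposite, as are those towards $a^{-1}p$ and $bp$. The smoothings are the pair $\{a,b\}$ and the curve $ab^{-1}$.

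If the corners $(a,a^{-1})$ and $(b,b^{-1})$ are good, (3.3) gives $\tau(a)+\tau(b)\ge|a|+|b|-8\delta$. Otherwise the other two corners are good. By (3.4) for $a,b^{-1}$, and symmetry, we may again assume $|b|\le4\delta$.

Put $w=\min\{(a|a^{-1}),(a|ba^{-1})\}$. Then $(a^{-1}|ba^{-1})\ge w-\delta$. Translating by $b^{-1}$ and moving the base point back to $p$ gives $(b^{-1}a^{-1}|a^{-1})\ge w-5\delta$. Since $p$ is on the axis of $ab$,
$$0=(a|b^{-1}a^{-1})\ge w-6\delta.$$
If $(a|a^{-1})\le6\delta$, then $\tau(a)\ge|a|+|b|-18\delta$. If $(a|ba^{-1})\le6\delta$, then $(ab^{-1}|ba^{-1})\le10\delta$, so
$$\tau(ab^{-1})\ge|a|-|b|-22\delta\ge|a|+|b|-30\delta.$$
This proves (3.2). ∎

Since $\Delta$ is $\mathrm{Mod}$-invariant, for fixed $\omega$ and bounded $\beta$ we have, uniformly in $\phi$,
$$i(\phi\omega,\beta)=\max_{\lambda\in\mathcal R(\omega)}i(\phi\lambda,\beta)+O(1).\tag{3.5}$$
If $\beta$ is admissible, then $i(\cdot,\beta)\asymp\ell$ on $\mathrm{ML}$. Applying (3.5) to the Liouville current therefore gives
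$$\ell(\phi\omega)\ll i(\phi\omega,\beta).\tag{3.6}$$

**Lemma 3.3.** *For every current $\beta$, the function $i(\cdot,\beta)$ is Lipschitz on $\mathrm{ML}$.*

*Proof.* Each $\lambda\in\mathcal R(\omega)$ has $\|\lambda\|\le\|\omega\|$. So (F2) holds, with the same constant, when $\zeta$ is any weighted closed geodesic. These are dense in the space of currents, and intersection with a fixed compactly supported current is continuous. See [B] for closed surfaces and [S2, BIPP] for cusped ones. Now pass to the limit. ∎

## 4. Two estimates for non-filling curves

**Lemma 4.1.** *Let $\gamma=(\gamma_1,\dots,\gamma_p)$ be a tuple of primitive closed geodesics, let $\alpha=\sum\gamma_j$, and let $S$ be the stabilizer of the tuple in $\Gamma$. Every coset $\phi S\subset\Gamma$ contains an element of norm $O(\ell(\phi\alpha))$.*

*Proof.* The union of the geodesics $\phi\alpha$ and $\sigma$ is a graph whose faces are discs or once-punctured discs. Repeatedly delete an edge outside $\phi\alpha$ that separates two distinct faces, not both punctured. Also prune edges with a free end. The faces remain discs or once-punctured discs. Call the final graph $\Theta$.

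Each component of $\Sigma\setminus\phi\alpha$ now contains either a single face or only punctured faces. The number of these components is bounded in terms of $\alpha$. So $\Theta$ has boundedly many faces. By Euler's formula it has boundedly many edges, once bivalent vertices are suppressed. Each $\phi\gamma_j$ uses each edge at most once. Hence the pairs $(\Theta,\phi\gamma)$ fall into finitely many classes up to homeomorphism, and so also up to isotopy and $\Gamma$.

Fix a representative $(\Theta_0,\phi_0\gamma)$ of each class, and homotope $\phi_0\sigma$ into $\Theta_0$. If $\psi\in\Gamma$ carries this representative to $(\Theta,\phi\gamma)$, then $\psi\phi_0\in\phi S$ and
$$\|\psi\phi_0\|\ll\ell(\psi\phi_0\sigma)\ll\operatorname{length}(\Theta)\le\ell(\phi\alpha)+\ell(\sigma)\ll\ell(\phi\alpha).\qquad∎$$

**Lemma 4.2.** *For every multicurve $\alpha\ne0$,*
$$m_1\{\eta\in P:\operatorname{fill}(\alpha+\eta)\le\delta\}\ll\delta^\kappa.$$

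*Proof. Step 1: a Diophantine condition.* By Lemma 4.1, every simple closed curve is $c=\psi c_*$, with $c_*$ in a fixed finite set and $\|\psi\|\ll\|c\|$. Invariance of $m$ and Lemma 2.2 give
$$m_1\{\eta:i(\eta,c)\le\varepsilon\}\le m\{y:\|y\|\le C\|c\|,\ i(y,c_*)\le\varepsilon\}\ll\varepsilon\|c\|^h.$$
There are $O(R^h)$ simple closed curves of norm at most $R$. So outside a set of measure $O(\varepsilon)$,
$$i(\eta,c)\ge\varepsilon\|c\|^{-2h-1}\quad\text{for all simple closed curves }c.\tag{4.1}$$
It suffices to show that (4.1) and $\operatorname{fill}(\alpha+\eta)<\delta$ together imply $\delta\gg\varepsilon^A$.

By density, choose a weighted simple closed curve $\zeta\in P$ with $i(\alpha+\eta,\zeta)<\delta$. Put $\nu=\sigma+\zeta/\delta$. Then $i(\eta,\nu)\le2$ and $i(\alpha,\nu)\ll1$.

*Step 2: surgery.* We claim that every simple closed curve $c$ is crossed by a simple closed curve $c'$ with
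$$i(c',\nu)\le i(c,\nu)+6/i(\eta,c).\tag{4.2}$$
Choose a simple closed curve $e$, projectively close to $\eta$, with $i(e,\nu)/i(e,c)\le3/i(\eta,c)$. A lift of $e$ meets successive lifts $l_j$ of $c$ at points $p_j$. Averaging over a period gives $j$ with $d_\nu(p_j,p_{j+2})\le6/i(\eta,c)$.

Choose $a\in\pi$ with $al_j=l_{j+2}$ and $d_\nu(ap_j,p_{j+2})\le i(c,\nu)$. Then $i(a,\nu)$ is at most the right side of (4.2). If $a$ fixed a point of the tree dual to $c$, it would invert the edge dual to $l_{j+1}$. This is impossible on an orientable surface, so $i(a,c)>0$. By Proposition 3.2, some element of $\mathcal R(a)$ has a component $c'$ crossing $c$. This component satisfies (4.2).

*Step 3: building a filling system.* Let $B$ be a component of an element of $\mathcal R(\alpha)$, so that $i(B,\nu)\ll1$. We enlarge $B$, keeping its union connected.

If $B$ does not fill, a regular neighbourhood of it has an essential nonperipheral boundary curve $c$. This curve is homotopic to a loop using each edge of $B$ at most twice. Hence $\|c\|\le i(c,\nu)\le2i(B,\nu)$, and every curve crossing $c$ crosses $B$. Add to $B$ the curve $c'$ from Step 2. By (4.1) and (4.2),
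$$i(B+c',\nu)\ll\varepsilon^{-1}i(B,\nu)^{2h+1}.$$
The subsurface filled by $B$ grows strictly. After a number of steps bounded in terms of $g,r$, we reach a filling $B$ with $i(B,\nu)\ll\varepsilon^{-A}$.

Each arc of $\zeta\setminus B$ is embedded in a disc or once-punctured disc. It can therefore be pushed to a path in $B$ using each edge at most twice. Thus
$$1=i(\zeta,\sigma)\le2\,i(\zeta,B)\,i(B,\sigma)\le2\delta\, i(B,\nu)^2\ll\delta\varepsilon^{-2A}.\qquad∎$$

## 5. One row and one column

On $(0,\infty)\times P\times P$, define the measure
$$dM=V^{-1}ht^{h-1}dt\,dm_1(\xi)\,dm_1(\eta).$$

**Proposition 5.1.** *Fix nonzero $\lambda,\mu\in\mathrm{ML}$ and $R\ge1$. Let $0<\delta\le1$, and let $G$ be a Lipschitz function on $\mathrm{ML}^2$ supported in*
$$K(\delta)=\{(x,y):\|x\|,\|y\|\le R,\ \operatorname{fill}(x+\mu)\ge\delta,\ \operatorname{fill}(\lambda+y)\ge\delta\}.$$
*Then*
$$L^{-h}\sum_{\phi\in\Gamma}G\Big(\frac{\phi\lambda}L,\frac{\phi^{-1}\mu}L\Big)=\int G\big(t\,i(\lambda,\eta)\xi,\ t\,i(\xi,\mu)\eta\big)\,dM+O(\delta^{-A}L^{-\kappa}\|G\|_{\rm Lip}).$$

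*Proof.* Write $U(\lambda,\mu)$ for the left side and $W(\lambda,\mu)$ for the integral.

*Step 1: perturbation.* Let $\lambda',\mu'$ be within $\varepsilon\le\delta/C$ of $\lambda,\mu$. If $\phi$ contributes to $U(\lambda',\mu')$, then $\operatorname{fill}(\lambda'+\phi^{-1}\mu'/L)\ge\delta/2$. By (2.2), $\|\phi\|\ll L/\delta$. If $(t,\xi,\eta)$ contributes to $W(\lambda',\mu')$, testing the second filling condition on $\eta$ gives $i(\lambda',\eta)\ge\delta/2$. So $t\le2R/\delta$.

By (F3), both $U$ and $W$ are $O(\delta^{-h}\|G\|_\infty)$. By (F2), replacing $(\lambda',\mu')$ by $(\lambda,\mu)$ changes each by $O(\varepsilon\delta^{-h-1}\|G\|_{\rm Lip})$.

*Step 2: products.* Suppose $G(x,y)=u(x)v(y)$, with $\|u\|_{\rm Lip},\|v\|_{\rm Lip}\le1$. Let $\chi_\lambda,\chi_\mu$ be probability densities on $\mathrm{ML}$, supported in the $\varepsilon$-balls about $\lambda,\mu$, with Lipschitz norms $O(\varepsilon^{-h-1})$. Put
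$$f_1(x,y)=u(x)\chi_\mu(y),\qquad f_2(x,y)=\chi_\lambda(x)v(y).$$
The substitution $\lambda'=x$, $\mu'=L\phi y$ gives the exact identity
$$\sum_{\phi\in\Gamma}\iint f_1(\phi x/L,L\phi y)f_2(x,y)\,dm\,dm=\iint\chi_\lambda(\lambda')\chi_\mu(\mu')\,U(\lambda',\mu')\,dm\,dm.\tag{5.1}$$

On the support of $f_j$, the norms and the area are bounded, and $\operatorname{fill}(x+y)\ge\delta/2$. By (2.2) and (F3), the sum $\sum_\phi f_j(\sqrt a\,\phi q)$ has $O(\delta^{-h})$ nonzero terms. By (F4), its $\mathcal S$-norm on $Y$ is $O(\varepsilon^{-A})$, uniformly in $a$. Apply (2.1) on each area level. The left side of (5.1) becomes
$$\frac1V\int_0^\infty\Big(\int_{Q^1}f_1(\sqrt a\,q)\,dq\Big)\Big(\int_{Q^1}f_2(\sqrt a\,q)\,dq\Big)ha^{h-1}da+O(\varepsilon^{-A}L^{-\kappa}).\tag{5.2}$$
Using polar coordinates in $x$, we find for almost every $a$ that
$$\int_{Q^1}f_1(\sqrt a\,q)\,dq=\int\chi_\mu(\mu')\int_Pu\Big(\frac{a\xi}{i(\xi,\mu')}\Big)\frac{dm_1(\xi)}{i(\xi,\mu')^h}\,dm(\mu').$$
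There is a symmetric formula for $f_2$. Insert both in (5.2), and substitute $a=t\,i(\xi,\mu')\,i(\lambda',\eta)$. The main term becomes $\iint\chi_\lambda\chi_\mu W\,dm\,dm$. By Step 1,
$$|U(\lambda,\mu)-W(\lambda,\mu)|\ll\varepsilon\delta^{-h-1}+\varepsilon^{-A}L^{-\kappa}.$$
Take $\varepsilon=\delta L^{-\kappa/(2A)}/C$.

*Step 3: general $G$.* Use a Lipschitz partition of unity at scale $\varepsilon'\le\delta/C$ in each factor. This approximates $G$ uniformly, within $O(\varepsilon'\|G\|_{\rm Lip})$, by a combination of $O(\varepsilon'^{-2n})$ products with coefficients at most $\|G\|_\infty$. The factors have Lipschitz norm $O(1/\varepsilon')$. The products are supported in $K(\delta/2)$, with $R+1$ in place of $R$. Apply Step 2 to the products and the supremum bound of Step 1 to the remainder. Take $\varepsilon'$ to be $\delta/C$ times a small negative power of $L$. ∎

**Lemma 5.2.** *For every multicurve $\alpha\neq0$ and fixed $R\ge1$,*
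$$\#\{\phi\in\Gamma:\|\phi\|\le RL,\ \operatorname{fill}(\alpha+\phi^{-1}\sigma/L)\le\delta\}\ll(\delta^\kappa+L^{-\kappa})L^h.$$

*Proof.* Replacing $L$ by $RL$, assume $R=1$. It suffices to treat the shell $L/2<\|\phi\|\le L$. Indeed, the $j$th dyadic shell is covered by the same estimate with parameters $(2^{-j}L,2^j\delta)$, and these bounds are summable. By (F3) we may assume that $\delta<1$ and $L$ is large.

Let $\mu_1,\mu_2$ be the invariant laminations of a pseudo-Anosov map. They are filling and uniquely ergodic. So $\max_j\operatorname{fill}(\mu_j+\xi)$ is positive on $P$, and hence bounded below. Some $\phi c_k$ has norm at least $L/(2n)$, and the same holds for $\phi^{-1}$. We can therefore choose $\lambda,\mu\in\{\mu_1,\mu_2\}$ with
$$\operatorname{fill}(\mu+\phi\sigma/L)\gg1,\qquad\operatorname{fill}(\lambda+\phi^{-1}\sigma/L)\gg1.$$
By Lemma 2.3, the point $(x,y)=(\phi\lambda/L,\phi^{-1}\mu/L)$ lies in $K(\delta_0)$, for a fixed $\delta_0>0$ and a fixed radius. Since $i(\mu,\phi\zeta)\ll i(\sigma,\phi\zeta)$ for $\zeta\in\mathrm{ML}$, we also have $\operatorname{fill}(\alpha+y)\le C\delta$.

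For each of the four pairs $(\lambda,\mu)$, majorize the indicator of these conditions by a function $0\le G\le1$ with $\|G\|_{\rm Lip}\ll1/\delta$. Choose it supported where the same conditions hold with constants relaxed by a factor $2$.

In the integral of Proposition 5.1 we then have $t\ll1$. Also $y=\|y\|\eta$ with $\|y\|\gg1$, because $\operatorname{fill}(\lambda+y)\le i(y,\lambda)/\|\lambda\|\ll\|y\|$. Thus $\operatorname{fill}(\alpha+\eta)\ll\delta$ on the support of the integrand. By Lemma 4.2, the count is $O((\delta^\kappa+\delta^{-1}L^{-\kappa})L^h)$. If $\delta<L^{-\kappa/2}$, first enlarge $\delta$ to that value. ∎

We now replace the laminations in Proposition 5.1 by filling multicurves. This removes the filling conditions on the support of $G$.

**Proposition 5.3.** *Let $\omega,\omega'\in\{\sigma,\sigma+c_1,\dots,\sigma+c_n\}$ and fix $R$. For every Lipschitz $G$ on $\mathbb R^n\times\mathbb R^n$ supported in $\{\|x\|,\|y\|\le R\}$,*
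$$L^{-h}\sum_{\phi\in\Gamma}G\Big(\frac{I(\phi\omega)}L,\frac{I(\phi^{-1}\omega')}L\Big)=\int G\big(t\,i(\omega,\eta)\xi,\ t\,i(\xi,\omega')\eta\big)\,dM+O(L^{-\kappa}\|G\|_{\rm Lip}).$$

*Proof.* Assume $G\ge0$ and $\|G\|_{\rm Lip}\le1$. For $\lambda\in\mathcal R(\omega)$ and $\mu\in\mathcal R(\omega')$, put
$$E_\lambda=i(\omega,\cdot)-i(\lambda,\cdot),\qquad E'_\mu=i(\omega',\cdot)-i(\mu,\cdot).$$
These functions are nonnegative and additive on bounded currents, and Lipschitz on $\mathrm{ML}$. At each lamination some $E_\lambda$ and some $E'_\mu$ vanish.

*Types.* Let $\theta=\sigma+\sum\lambda+\sum\mu$, with sums over $\mathcal R(\omega)$ and $\mathcal R(\omega')$. By Proposition 3.2 we can assign to each $\phi$ a *type* $(\lambda,\mu)$ such that
$$E_\lambda(\phi^{-1}\theta)\le C_1,\qquad E'_\mu(\phi\theta)\le C_1.\tag{5.3}$$
The same bounds hold with $\theta$ replaced by any of its summands. For the summand $\sigma$ they say
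$$\|I(\phi\omega)-\phi\lambda\|\le C_1,\qquad\|I(\phi^{-1}\omega')-\phi^{-1}\mu\|\le C_1.\tag{5.4}$$

*Cutoffs.* Let $C_1/L<\varepsilon<1/16$. For each pair $(\lambda,\mu)$ choose functions $\chi^0,\chi^+,\chi^-:\mathrm{ML}^2\to[0,1]$, of Lipschitz norm $O(1/\varepsilon)$, as follows.

- $\chi^0=1$ if both $\operatorname{fill}(x+\mu)$ and $\operatorname{fill}(\lambda+y)$ are at least $2\varepsilon$. It vanishes if either is at most $\varepsilon$.
- $\chi^+=1$ if both $E_\lambda(y)$ and $E'_\mu(x)$ are at most $\varepsilon$. It vanishes if either is at least $2\varepsilon$.
- $\chi^-=1$ if all $E_{\lambda'}(y)$ with $\lambda'\ne\lambda$ and all $E'_{\mu'}(x)$ with $\mu'\ne\mu$ are at least $2\varepsilon$. It vanishes if any of them is at most $\varepsilon$.

Apply (5.3) to the summands $\lambda$ and $\mu$ of $\theta$. It shows that, at $(x,y)=(\phi\lambda/L,\phi^{-1}\mu/L)$,
$$\chi^-\le\mathbf 1[\phi\text{ has type }(\lambda,\mu)]\le\chi^+.$$

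Only elements with $\|\phi\|\le(R+1)L$ contribute to the original sum, before or after the replacement (5.4). Apply Lemma 5.2 to $\phi$ and $\phi^{-1}$ with $\delta=2\sqrt\varepsilon$, and then Lemma 2.3. This gives $\chi^0=1$ for all but $O(\varepsilon^\kappa L^h)$ of these elements. Up to $O(\varepsilon^\kappa)$, the left side of the proposition therefore lies between the two quantities
$$\sum_{\lambda,\mu}L^{-h}\sum_{\phi\in\Gamma}(G\chi^0\chi^\pm)(\phi\lambda/L,\phi^{-1}\mu/L).$$
By Proposition 5.1 these equal
$$\int\sum_{\lambda,\mu}(G\chi^0\chi^\pm)\big(t\,i(\lambda,\eta)\xi,\ t\,i(\xi,\mu)\eta\big)\,dM+O(\varepsilon^{-A}L^{-\kappa}).\tag{5.5}$$

*Main terms.* Where a summand of (5.5) is nonzero, we have
$$t\,i(\lambda,\eta)\le R,\qquad i(\xi,\mu)\ge\varepsilon,\qquad t\,i(\xi,\mu)E_\lambda(\eta)\le2\varepsilon.$$
Hence $t\le t\,i(\omega,\eta)\le R+2$. By Lemmas 2.2 and 4.2, the following hold on $\{t\le R+2\}$ outside a set of measure $O(\varepsilon^\kappa)$:

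- $t$, all $\operatorname{fill}(\lambda+\eta)$ and all $\operatorname{fill}(\xi+\mu)$ are at least $\varepsilon^{1/4}$;
- the numbers $E_\lambda(\eta)$ are pairwise $\varepsilon^{1/4}$-separated, and so are the numbers $E'_\mu(\xi)$.

At such a point the scalars $t\,i(\lambda,\eta)$ and $t\,i(\xi,\mu)$ are at least $\varepsilon^{1/2}$. Since $\varepsilon^{3/4}\ge2\varepsilon$, we get $\chi^0\chi^\pm=1$ for the unique pair with $E_\lambda(\eta)=E'_\mu(\xi)=0$, and $\chi^\pm=0$ for every other pair. So the integrand of (5.5) equals the required integrand there.

The total error is $O(\varepsilon^\kappa+\varepsilon^{-A}L^{-\kappa})$. Take $\varepsilon$ to be a small negative power of $L$. ∎

## 6. Most mapping classes are nearly of rank one

**Lemma 6.1.** *For all but $O(L^{h-\kappa})$ of the elements $\phi\in\Gamma$ with $\|\phi\|\le L$, we have for all $k,l$*
$$i(\phi c_k,c_l)=\frac{i(\phi c_k,\sigma)\,i(\phi\sigma,c_l)}{\|\phi\|}+O(L^{1-\kappa}).$$

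*Proof.* By dyadic summation, assume $L/2<\|\phi\|\le L$. Fix $k,l$. For $u,v\in\{0,1\}$ put
$$e_{uv}=L^{-1}\,i\big(\phi(\sigma+uc_k),\ \sigma+vc_l\big).$$
All four numbers lie in $[e_{00},4e_{00}]$. Set
$$X=\log\frac{e_{11}}{e_{00}}-\log\frac{e_{01}}{e_{00}}-\log\frac{e_{10}}{e_{00}}.$$
Let $w\ge0$ be Lipschitz, supported in $[1/4,2]$, and equal to $1$ on $[1/2,1]$.

When $w(e_{00})X^2$ is expanded, each term involves at most three of the four entries. Any three entries of a $2\times2$ matrix lie in the union of one row $u$ and one column $v$. Take $\omega=\sigma+uc_k$ and $\omega'=\sigma+vc_l$. The three entries are then linear functions of
$$(x,y)=\big(I(\phi\omega)/L,\ I(\phi^{-1}\omega')/L\big).$$
Consider the cone where these entries lie in $[e_{00},4e_{00}]$ and $\|x\|,\|y\|\le4e_{00}$. On it the term is Lipschitz with bounded support. Extend it to a compactly supported Lipschitz function, and apply Proposition 5.3.

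In the resulting integral, each entry $e_{u'v'}$ is replaced by
$$t\,i(\sigma+u'c_k,\eta)\,i(\xi,\sigma+v'c_l),$$
whichever row and column were used. This matrix has rank one, so its value of $X$ is zero. The main terms therefore add up to zero, and
$$\sum_{\phi\in\Gamma}w(e_{00})X^2\ll L^{h-\kappa}.$$
So $|X|\le L^{-\kappa/4}$, with $O(L^{h-\kappa/2})$ exceptions. Finally,
$$\|\phi\|\,i(\phi c_k,c_l)-i(\phi c_k,\sigma)\,i(\phi\sigma,c_l)=L^2(e_{00}e_{11}-e_{01}e_{10})=O(L^2|X|).\qquad∎$$

By (5.4) with $\omega=\omega'=\sigma$, we can choose $\xi_\phi,\eta_\phi\in P$ with
$$I(\phi\sigma)=\|\phi\|\xi_\phi+O(1),\qquad I(\phi^{-1}\sigma)=\|\phi\|\eta_\phi+O(1).$$

**Theorem 6.2.** *Fix $R\ge1$.*

*(i) For every Lipschitz $G$ on $(0,\infty)\times P\times P$ that vanishes for $t\ge R$,*
$$L^{-h}\sum_{\phi\in\Gamma}G(\|\phi\|/L,\xi_\phi,\eta_\phi)=\int G\,dM+O(L^{-\kappa}\|G\|_{\rm Lip}).$$

*(ii) All but $O(L^{h-\kappa})$ of the elements $\phi\in\Gamma$ with $\|\phi\|\le RL$ satisfy, for every $\lambda\in\mathrm{ML}$,*
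$$\phi\lambda=\|\phi\|\,i(\lambda,\eta_\phi)\,\xi_\phi+O(L^{1-\kappa}\|\lambda\|).\tag{6.1}$$
*For a fixed multicurve $\omega$ and a fixed bounded current $\beta$, the same elements satisfy*
$$i(\phi\omega,\beta)=\|\phi\|\,i(\omega,\eta_\phi)\,i(\xi_\phi,\beta)+O(L^{1-\kappa}).\tag{6.2}$$

*Proof.* (i) Multiply $G$ by a cutoff that vanishes for $t\le\varepsilon$ and equals $1$ for $t\ge2\varepsilon$. By (F3), both sides change by $O(\varepsilon^h\|G\|_\infty)$. The result is a function of $(t\xi,t\eta)$ with Lipschitz norm $O(\|G\|_{\rm Lip}/\varepsilon)$. Extend it to $\mathbb R^{2n}$, and apply Proposition 5.3 with $\omega=\omega'=\sigma$. Take $\varepsilon$ to be a small negative power of $L$.

(ii) Lemma 6.1, read with $l$ fixed, says
$$\phi^{-1}c_l=\|\phi\|\,i(\xi_\phi,c_l)\,\eta_\phi+O(L^{1-\kappa}).$$
Intersecting with $\lambda$ and using (F2) gives the $l$th coordinate of (6.1). By Lemma 3.3, (6.2) then holds with any $\lambda\in\mathcal R(\omega)$ in place of $\omega$. Take the maximum over $\lambda$. Use (3.5) on the left and the exact formula of Proposition 3.2 on the right. ∎

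## 7. Proofs of the counting theorems

### Proof of Theorem B

Let $\alpha$ and $S$ be as in Lemma 4.1. For a current $\nu$, put
$$\Phi_\gamma(\nu)=\Phi\big(i(\gamma_1,\nu),\dots,i(\gamma_p,\nu)\big).$$
Let $F(\phi)=\Phi_\gamma(\phi^{-1}\beta)$. We must estimate $N(L)=\#\{\phi S:F(\phi)\le L\}$.

**Step 1: unfolding.** By Lemma 4.1 and (3.6), if $T$ is a large enough constant, every coset counted by $N(L)$ contains an element of norm at most $TL$. Let $\rho$ equal $1$ on $[0,T]$, vanish on $[T+1,\infty)$, and be linear in between. Then
$$N(L)=\sum_{\phi\in\Gamma}\mathbf 1[F(\phi)\le L]\ \frac{\rho(\|\phi\|/L)}{\max\{1,\sum_{s\in S}\rho(\|\phi s\|/L)\}}.\tag{7.1}$$
Every summand lies in $[0,1]$, and vanishes unless $\|\phi\|\le(T+1)L$.

**Step 2: truncating the stabilizer.** Let $0<\delta<1$. Discard the exceptions to Theorem 6.2(ii), and the elements with $\operatorname{fill}(\alpha+\phi^{-1}\sigma/L)\le\delta$. By Lemma 5.2, we discard $O((\delta^\kappa+L^{-\kappa})L^h)$ elements.

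Suppose $\phi$ remains and $s\in S$ contributes to the denominator. By (2.2),
$$\delta\|s\|\le\|s^{-1}(\alpha+\phi^{-1}\sigma/L)\|=\|\alpha\|+\|\phi s\|/L\le C.$$
So $s$ lies in $S_\delta=\{s\in S:\|s\|\le C/\delta\}$, which has $O(\delta^{-h})$ elements. Define
$$w_\delta(t,\eta)=\frac{\rho(t)}{\max\{1,\sum_{s\in S_\delta}\rho(t\,i(s\sigma,\eta))\}},\qquad \widehat F(t,\xi,\eta)=t\,i(\xi,\beta)\,\Phi_\gamma(\eta).$$
Then $\|w_\delta\|_{\rm Lip}\ll\delta^{-h-1}$, and $\widehat F$ is Lipschitz for bounded $t$.

Apply (6.1) to the curves $sc_k$ and add the norms. For $s\in S_\delta$ this gives
$$\|\phi s\|=\|\phi\|\,i(s\sigma,\eta_\phi)+O(\delta^{-1}L^{1-\kappa}).$$
So the fraction in (7.1) equals $w_\delta(\|\phi\|/L,\eta_\phi)+O(\delta^{-h-1}L^{-\kappa})$. By (6.2),
$$F(\phi)/L=\widehat F(\|\phi\|/L,\xi_\phi,\eta_\phi)+O(L^{-\kappa}).$$

**Step 3: equidistribution.** Let $CL^{-\kappa}\le\varepsilon<1/4$. Bound the indicator in (7.1) above and below by $O(1/\varepsilon)$-Lipschitz functions of $\widehat F$ that agree with $\mathbf 1[\widehat F\le1]$ outside $\{|\widehat F-1|\le2\varepsilon\}$. Since $\widehat F$ is linear in $t$, this set meets $\{t\le T+1\}$ in $M$-measure $O(\varepsilon)$.

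Restore the discarded elements, apply Theorem 6.2(i), and take $\varepsilon$ to be a small negative power of $L$. We obtain
$$L^{-h}N(L)=Z_\delta+O(\delta^\kappa+\delta^{-A}L^{-\kappa}),\qquad Z_\delta=\int\mathbf 1[\widehat F\le1]\,w_\delta\,dM.\tag{7.2}$$

As $\delta\to0$, the number $Z_\delta$ decreases to $Z_0$, which is defined using all of $S$. Compare (7.2) for $\delta$ and for $\delta'<\delta$, and let $L\to\infty$. This gives $|Z_\delta-Z_{\delta'}|\ll\delta^\kappa$, and hence $|Z_\delta-Z_0|\ll\delta^\kappa$. Taking $\delta=L^{-\kappa/(2A)}$ and renaming the exponent, we get
$$N(L)=Z_0L^h+O(L^{h-\kappa}).$$
Every exponent used depends only on the topological type of $\Sigma$ and on the exponent in (2.1).

**Step 4: the constant.** By Lemma 4.2, the open set $\{y\in\mathrm{ML}:\operatorname{fill}(\alpha+y)>0\}$ has full measure. By (2.2), $S$ acts on it properly discontinuously. Let $m_S$ be the measure on the quotient, normalized by $\int f\,dm=\int\sum_{s\in S}f(sy)\,dm_S$. Setting $y=t\eta$, we have
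$$Z_0=\frac1V\int_P\int\mathbf 1[i(\xi,\beta)\Phi_\gamma(y)\le1]\ \min\Big\{1,\sum_{s\in S}\rho(\|sy\|)\Big\}\,dm_S(y)\,dm_1(\xi).$$
Since $Z_0=\lim L^{-h}N(L)$, it does not depend on $T$. Let $T\to\infty$, so that the minimum increases to $1$. By homogeneity and the identity $\int_Pi(\xi,\beta)^{-h}dm_1=v(\beta)$, we get $Z_0=c(\gamma,\Phi)\,v(\beta)$ with
$$c(\gamma,\Phi)=V^{-1}\,m_S\{\Phi_\gamma\le1\}.\tag{7.3}$$
This is finite because $Z_0$ is finite. It is positive because $\{\Phi_\gamma\le1\}$ is a neighbourhood of $0$ in $\mathrm{ML}$. ∎

### Proof of Theorem A

Write $\mathcal BJ=\sum_{j=1}^pb_j\gamma_j$, with distinct primitive $\gamma_j$ and $b_j>0$. Put $\Phi(x)=\sum b_j|x_j|$.

The equivariant map $\Gamma\gamma\to\Gamma(\mathcal BJ)$ has fibres of constant size $e\le p!$. By [S1, Lemma 3.3], the index
$$s=[\operatorname{Stab}_\Gamma(\mathcal BJ):\operatorname{Stab}_\Gamma(J)]$$
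is finite. So $\mathcal B:\Gamma J\to\Gamma(\mathcal BJ)$ is exactly $s$-to-one. The count in Theorem A is therefore $s/e$ times the count in Theorem B. This proves Theorem A, with $c(J)=(s/e)\,c(\gamma,\Phi)$. ∎
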